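\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Projective space has non-rational terminal degenerations exactly in dimensions at least 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\Q{\text{\bf Q}}
\def\p{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

A {\it degeneration of $\P^n$} is a normal complex variety which occurs as a fiber of a flat projective family over a smooth curve, all other fibers being isomorphic to $\P^n$. How singular must such a variety be before it can fail to be rational?

The question is well understood if arbitrary rational varieties are allowed as the other fibers. The limit is ruled, by Matsusaka \cite[Theorem IV.1.6]{Kollarbook}. It is rational if it is klt of dimension at most 3, by de Fernex and Fusi \cite{DFF} together with Hacon and M\textsuperscript{c}Kernan \cite{HM}. It is also rational if it is smooth, by Kontsevich and Tschinkel \cite{KT}, who built on Nicaise and Shinder \cite{NS}. On the other hand, Totaro found non-rational limits which are terminal of any dimension at least 5, or canonical of dimension 4 \cite{Totaroterminal}. His rational fibers are singular quartics, multiplied by projective spaces. Perry then found terminal examples of dimension 4 \cite{Perry}.

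For projective space itself, Totaro had earlier given non-rational klt degenerations in all dimensions at least 4, following a suggestion of de Fernex \cite[proof of Corollary 4.1]{Totarohyper}. They are cones over hypersurfaces. DeVleming, Li and Torres discuss terminal and canonical degenerations of this kind \cite[section 6]{DLT}, and H\"oring and Peternell study the canonical degenerations of $\P^3$ \cite{HP}.

In this paper, we determine exactly when the rational fibers in the theorem of \cite{Totaroterminal} can all be taken to be $\P^n$. This is possible for terminal singularities if and only if $n\geq 6$, and for canonical singularities if and only if $n\geq 5$. The examples come from the same cone construction, applied to the stably irrational cubic 3-folds of Engel, de Gaay Fortman and Schreieder \cite{EGFS}. The main work is to show that every canonical degeneration of $\P^4$ and every terminal degeneration of $\P^5$ is rational. We do this by studying limits of lines, with no assumption of $\Q$-factoriality.

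For $n\geq 8$, a single terminal singular point suffices. We do not know whether $\P^6$ or $\P^7$ has a non-rational terminal degeneration with isolated singularities.

\section{The example}

\begin{theorem}
\label{main}
There is a non-rational degeneration of $\P^n$ with terminal singularities if and only if $n\geq 6$. There is one with canonical singularities if and only if $n\geq 5$.

In these ranges, the degeneration can be chosen $\Q$-factorial and not stably rational.
\end{theorem}

Thus the first dimensions in which $\P^n$ has a non-rational klt, canonical or terminal degeneration are 4, 5 and 6. One formula gives all three examples.

\begin{proof} (Theorem \ref{main}, existence)
A very general cubic 3-fold is not stably rational \cite[Corollary 1.4]{EGFS}. Fix such a smooth cubic $Y=\{f(x_0,\ldots,x_4)=0\}$. For $n\geq 4$, give $x_0,\ldots,x_n$ weight 1 and $u$ weight 3, and set
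$$X=\{f(x_0,\ldots,x_4)=tu\}\subset \P(1^{n+1},3)\times A^1_t.$$
This is flat over $A^1$. For $t\neq 0$ we can eliminate $u$, and so the fiber is $\P^n$. The fiber $X_0$ is birational to $Y\times \P^{n-3}$, hence not stably rational. It is $\Q$-factorial, because its homogeneous coordinate ring is a polynomial ring over the factorial ring $\C[x_0,\ldots,x_4]/(f)$.

Let $Z$ be a terminal projective variety with $-K_Z\sim_{\Q}rL$, where $L$ is an ample line bundle. The cone over $(Z,L)$ is klt if $r>0$, canonical if $r\geq 1$, and terminal if $r>1$ \cite[Lemma 3.1]{Kollarsing}. Applied to $(Y,O(1))$, where $r=2$, this shows that $Y'=\{f=0\}\subset\P^n$ is terminal. Now $X_0$ is the projective cone over $(Y',O(3))$, where $r=(n-2)/3$. So $X_0$ is klt for $n=4$, canonical for $n=5$, and terminal for $n\geq 6$.
\end{proof}

\begin{remark}
Very general quartic hypersurfaces of every positive dimension are not stably rational \cite[Theorem 1.1]{BBPZ}. Take $f$ to define a smooth one in $\P^n$, and give $u$ weight 4. Then $X_0$ has one singular point, and $r=(n-3)/4$. So $X_0$ is terminal for $n\geq 8$.
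\end{remark}

\section{Limits of lines}

By the result in dimension at most 3 quoted above, it remains to prove that a degeneration $X_0$ of $\P^n$ is rational in two cases: $n=4$ and $X_0$ is canonical, or $n=5$ and $X_0$ is terminal. We assume from now on that we are in one of these cases.

View the family $X$ over the local ring $R$ of the base curve, with uniformizer $t$ and fraction field $K$. We may make finite base changes, since they do not alter $X_0$. By Tsen's theorem, $X_K\cong\P^n_K$. The scheme $X$ is normal, and its class group is generated by the closure $H$ of a hyperplane. Hence $H$ is $\Q$-Cartier and ample. It is Cartier along the smooth locus of $X_0$, and $-K_{X_0}\sim(n+1)H|_{X_0}$. In particular $X_0$ is a klt Fano variety, and so it is rationally connected \cite{Zhang}.

Write $X-H=\Spec A$, with $A[1/t]=K[x_1,\ldots,x_n]$. The sections of $dH$ are the elements of $A$ of degree at most $d$. Let $v$ be the valuation of $F=K(x_1,\ldots,x_n)$ given by $X_0$. Write $O$ for its valuation ring and $F_0=\C(X_0)$ for its residue field.

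Choose a resolution $\widetilde X_0\to X_0$ which is an isomorphism over the smooth locus, such that the preimage of the singular locus is a divisor. There is a countable union $\Sigma$ of proper closed subsets of $X_0$, containing the singular locus, such that every rational curve not contained in $\Sigma$ lifts to a free curve on $\widetilde X_0$ \cite[Theorem II.3.11]{Kollarbook}. After a base change, fix an $R$-point $y$ of $X-H$ whose reduction $y_0$ lies outside $\Sigma$.

For a field $\kappa\supset\C$, the {\it degree} of a map $\varphi\colon\P^1_\kappa\to X_0$ means the degree of $\varphi^*H$. We call $\varphi$ {\it generic} if its image contains the generic point of $X_0$.

\begin{lemma}
\label{third}
A nonconstant map $\varphi$ whose image is not contained in $\Sigma$ has degree greater than $1/3$. If $\varphi$ is generic and passes through $y_0$, then it has degree at least $1$.
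\end{lemma}

\begin{proof}
Spread $\varphi$ out over a complex variety, specialize to a very general point, and lift to $\widetilde X_0$. Let $a_i\geq 0$ be the discrepancies of the exceptional divisors $\Delta_i$. Then
\begin{equation}
\label{discrep}
(n+1)\deg\varphi=-K_{\widetilde X_0}\cdot\varphi+\sum a_i\,\Delta_i\cdot\varphi.
\end{equation}
Freeness gives $-K_{\widetilde X_0}\cdot\varphi\geq 2$. For $n=4$, it follows that $\deg\varphi\geq 2/5$. For $n=5$, we get $\deg\varphi\geq 1/3$. Here all $a_i$ are positive, so equality would put the curve in the smooth locus, where degrees are integers.

In the second statement, the specialized curve joins $y_0$ to a very general point. It is therefore very free \cite[Theorem II.3.11]{Kollarbook}, and $-K_{\widetilde X_0}\cdot\varphi\geq n+1$.
\end{proof}

Let $L$ be an algebraically closed field with a nontrivial real valuation and a local homomorphism $R\to O_L$, which may send $t$ to zero. Let $\kappa$ be its residue field. A {\it line} over $L$ is an $R$-algebra homomorphism $\Phi\colon A\to L[\tau]$, with image not in $L$, such that $\deg\Phi(g)\leq\deg g$ for all $g$. When $L\supset K$, this is just a parametrized line $x=b+\tau c$.

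A {\it disc of $\Phi$} is a closed disc $\tau_0+\lambda O_L$ such that all the polynomials $\Phi(g)(\tau_0+\lambda\tau)$ lie in $O_L[\tau]$, and their reductions define a nonconstant map $A^1_\kappa\to X_0-H$. We extend this map to $\P^1_\kappa$, and so speak of the degree of a disc and of generic discs. Since $A$ is finitely generated, every $\tau_0\in L$ with $\Phi(A)(\tau_0)\subset O_L$ lies in a disc of $\Phi$: take $|\lambda|$ as large as integrality allows.

\begin{lemma}
\label{sum}
The degrees of the discs of a line add up to at most $1$.
\end{lemma}

\begin{proof}
Distinct discs of $\Phi$ are disjoint, because if one properly contained the other, the smaller would have constant reduction. Take finitely many discs, with reductions $\varphi_i$. For some $d>0$, there is a section $g$ of the very ample divisor $dH$ vanishing at none of the points $\varphi_i(\infty)$. Then $g\circ\varphi_i$ is a polynomial of degree $d\deg\varphi_i$, and so $\Phi(g)$ has that many roots in the $i$th disc. It has at most $d$ roots in all.
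\end{proof}

We will apply this to projections, using the ruled residue theorem of Nagata and Ohm \cite{Ohm}. For a valuation on a field $F_1(\tau)$, that theorem says that the residue field is either algebraic over the residue field of $F_1$, or a simple transcendental extension of a finite extension of it.

For use in dimension 5, we allow a larger ground field $K'\supset K$. Let $v'$ be a discrete valuation of $F'=K'(x_1,\ldots,x_n)$ extending $v$. Write $O'$ for its valuation ring, $E$ for its residue field, and $k$ for the residue field of $K'$. Call $v'$ {\it good} if $E$ has transcendence degree $n$ over $k$ and the following holds.
\begin{quote}
Suppose that a line $x=b+\tau c$ over $L\supset K'$ embeds $F'$ in $L(\tau)$ so that the Gauss valuation restricts to $v'$. If $E\subset\kappa(\tau)$ is not contained in $\kappa$, then $O_L$ is a disc of the line.
\end{quote}
Such a disc is automatically generic. The valuation $v$ is good, because $F_0$ is the fraction field of $A/tA$.

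\begin{lemma}
\label{project}
Let $v'$ be good. For $p\in\P^n(K')$, let $F_p\subset F'$ be the function field of the space of lines through $p$, and let $E_p$ be its residue field. Then $E=E'(s)$, with $s$ transcendental and $[E':E_p]\leq 2$. For $p=y$, we have $E=E_y(s)$.
\end{lemma}

\begin{proof}
We have $F'=F_p(\tau)$, where $\tau$ is a parameter on the generic line through $p$. As $E_p$ has transcendence degree at most $n-1$ over $k$, the ruled residue theorem gives $E=E'(s)$, with $e=[E':E_p]$ finite.

Extend the valuation of $F_p$ to an algebraic closure $L$. The subring $O'\otimes_{O'\cap F_p}O_L$ of $L(\tau)$ maps onto $E\otimes_{E_p}\kappa$, a product of $e$ fields. So $L(\tau)$ has $e$ distinct valuations which extend both $v'$ and the valuation of $L$, and for which $E\not\subset\kappa$. Since $L$ is algebraically closed, each of these residually transcendental extensions is the Gauss valuation of a closed disc. By goodness, the line has $e$ generic discs. Lemmas \ref{third} and \ref{sum} give $e\leq 2$.

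Now let $p=y$. The point $y$ of the line lies in a disc, whose reduction passes through $y_0$. If it is one of our $e$ discs, then it has degree at least 1, and $e=1$. If not, we have $e+1$ discs of degree greater than $1/3$, and again $e=1$.
\end{proof}

\begin{proof} (Theorem \ref{main}, canonical 4-folds)
Lemma \ref{project} for $v$ gives $F_0=E_y(s)$. The field $F_y$ is rational over $K$, and so the ruled residue theorem gives $E_y=E_2(s')$, where $E_2$ is the function field of a surface. That surface is dominated by $X_0$. It is therefore rationally connected, hence rational. So $X_0$ is rational.
\end{proof}

\section{Functions constant on limits of lines}

From now on, $n=5$. Limits of lines need not connect two general points of $X_0$. In this section we replace $v$ by a good valuation for which they do. The original field $F_0$ will be the field of invariants of a vector group acting on the new residue field.

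Let $a_1,\ldots,a_5$ be variables, and let $D=\sum a_i\,\partial/\partial x_i$. Let $B\subset F[a]$ be the $O$-algebra generated by all $D^jg$ with $g\in A$ and $j\geq 1$. It is finitely generated, graded by degree in $a$, and stable under $D$. We have $B[1/t]=F[a]$ and $B_1\cong\Omega_{O/R}$. The normalization $N$ of $B$ is graded and finite over $B$, and it is stable under $D$ by Seidenberg's theorem \cite{Seidenberg}. After adjoining a root of $t$, Abhyankar's lemma lets us assume that $N/tN$ is reduced.

Let $\xi\in X_0(\overline{F_0})$ be the geometric generic point. By flatness, the affine cone $T=\Spec(B\otimes_O\overline{F_0})$ has pure dimension 5. A point $b$ of $T$ defines a map $\varphi\colon A^1\to X_0-H$ with $\varphi(0)=\xi$, by
$$g\mapsto\sum_j b(D^jg)\,\tau^j/j!.$$
This map determines $b$. Scaling in $T$ replaces $\varphi(\tau)$ by $\varphi(\lambda\tau)$. The next proof is an affine form of Mori's bend-and-break.

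\begin{lemma}
\label{sweep}
The curves in any irreducible component of $T$ sweep out a variety of dimension at least $3$ over $\overline{F_0}$.
\end{lemma}

\begin{proof}
The fiber over $\xi$ of the map $\varphi\mapsto\varphi(1)$ contains the vertex of the component. So it suffices to show that any irreducible component $S$ of this fiber has dimension $s\leq 2$. Suppose that $s>0$. Take the closure in $T\times A^1$ of the set of pairs $(\varphi(\lambda\tau),\lambda)$ with $\varphi\in S$ and $\lambda\neq 0$. Its fiber $S_\infty$ over $\lambda=0$ has dimension $s$.

Let $\psi\in S_\infty$ be nonconstant. Over the algebraic closure $L$ of $\overline{F_0}((\epsilon))$, there are $\Phi\in S(L)$ and $\lambda$ with $0<|\lambda|<1$ such that $\Phi(\lambda\tau)$ reduces to $\psi$. Thus $\Phi$ is a line, and $\lambda O_L$ is one of its discs. Since $\Phi(1)=\xi$, the point 1 lies in a second disc, which is generic. Lemmas \ref{third} and \ref{sum} give $\deg\psi<2/3$. By \eqref{discrep}, $-K_{\widetilde X_0}\cdot\psi\leq 3$.

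As $\psi$ is free, the space of maps $\P^1\to\widetilde X_0$ sending 0 to $\xi$ has dimension $-K_{\widetilde X_0}\cdot\psi$ at $\psi$. The maps $\psi(\tau/(1+\mu\tau))$ are distinct as $\psi$ and $\mu$ vary, since the preimage of $H$ determines $\mu$. Taking $\psi$ general, we get $s+1\leq 3$.
\end{proof}

Let $k\subset F_0$ be the field of residues of those $z\in O$ with $Dz\in tN$. For such $z$, all $D^jz$ with $j\geq 1$ lie in $tN$, and so $z$ is constant on the curves in $T$. By Lemma \ref{sweep}, $k$ has transcendence degree $m\leq 2$ over $\C$. As $X_0$ is rationally connected, $k$ is rational over $\C$. Choose $z_1,\ldots,z_m\in O$ whose residues generate $k$.

Let $\zeta_1,\ldots,\zeta_m$ be new variables, and put $K'=K(\zeta)$, $F'=F(\zeta)$ and $D\zeta_i=0$. A {\it base derivation} is one of the form $\sum c_i\,\partial/\partial\zeta_i$ with $c_i\in K'$. It kills $F[a]$ and commutes with $D$. Given $w_1,\ldots,w_m$ with $F[w]=F[\zeta]$, let $P$ be obtained from $O[w]$ by inverting all elements congruent modulo $t$ to a unit of $O$. Thus $P/tP=F_0[w]$.

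\begin{lemma}
\label{zoom}
There are such coordinates $w_i$, and base derivations $\theta_i$, with these properties:
\begin{enumerate}
\item[(1)] $\zeta_i-z_i\in tO[w]$;
\item[(2)] $\theta_i$ preserves $P$ and induces $\partial/\partial w_i$ on $F_0[w]$;
\item[(3)] $D(P)\subset N_1\otimes_OP$;
\item[(4)] the induced derivation $\overline D\colon F_0(w)\to(N_1/tN_1)\otimes_{F_0}F_0(w)$ has kernel $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The choice $w_i=(\zeta_i-z_i)/t$ and $\theta_i=t\,\partial/\partial\zeta_i$ satisfies (1)--(3). Whenever (4) fails, we will improve the choice by a N\'eron blow-up. Note that (1) implies that $P$ contains the ring $R'=R[\zeta]_{(t)}$, whose residue field maps isomorphically to $k$.

Suppose that (1)--(3) hold and (4) fails. We first find a linear polynomial in the kernel, as in Ostrowski's theorem on integrals. By (2), $\overline D$ commutes with the $\partial/\partial w_i$. In particular, $\overline Dw_i$ is independent of $w$. Take an element $p/q$ of the kernel outside $k$, written in lowest terms, with $q$ monic for a graded monomial order. Then $q$ divides $\overline Dq$, which involves only monomials smaller than the leading one of $q$. So $\overline Dq=\overline Dp=0$. One of $p,q$ has positive degree. Differentiating it, we find a polynomial $\sum\lambda_iw_i-g$ of degree 1 in the kernel. Differentiating again shows that all $\lambda_i$ are in $k$.

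Make an affine change of the $w_i$ over $O$, with linear part reducing into $GL_m(k)$, so that this polynomial becomes $w_m$. Make the corresponding linear change of the $\theta_i$ over $R'$. Then (1)--(3) still hold, and $Dw_m\in tN_1\otimes P$.

Now replace $w_m$ by $w_m'=w_m/t$, and $\theta_m$ by $t\theta_m$. The new ring $P$ contains the old one, and (1) and (3) persist. So does (2), except that for $m=2$ the reduction of $\theta_1w_2'$ may be nonzero. But $\theta_1w_2'$ lies in the old ring $P$, and so its new reduction lies in $F_0[w_1]$. We restore (2) by subtracting from $w_2'$ a lift to $O[w_1]$ of an antiderivative of that polynomial.

It remains to see that the process stops. Each step raises by one the valuation of the constant $J=\det(\partial\zeta_i/\partial w_j)\in F^*$. Let $c_i\in O$ be the constant term of $\zeta_i\in O[w]$. Expand $D\zeta_i=0$ by the chain rule and set $w=0$. By (3),
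$$Dc_1\wedge\cdots\wedge Dc_m\in J\cdot\Lambda^mN_1.$$
The residues of the $c_i$ are algebraically independent by (1), and so this element is not divisible by $t$ in $\Lambda^mB_1$. Fix $l$ with $t^lN_1\subset B_1$. Then $v(J)\leq ml$.
\end{proof}

Let $v'$ be the valuation of $F'$ with ring $O'=O[w]_{(t)}$. Its residue field is $E=F_0(w)$, and that of $K'$ is $k$. By (3), $D$ preserves the ring generated by $N$ and $O'$. By (4), $k$ is algebraically closed in $E$.

\begin{lemma}
\label{good}
The valuation $v'$ is good.
\end{lemma}

\begin{proof}
Clearly $E$ has transcendence degree 5 over $k$. Let $x=b+\tau c$ be a line whose Gauss valuation induces $v'$, and suppose that $O_L$ is not a disc of it. Then every element of $A$ has constant reduction. We must show the same for $O'$.

Adjoin to $L$ a variable $\sigma$ with the Gauss valuation, take an algebraic closure, and replace $b$ by $b+\sigma c$. We may thus assume that evaluation at $b$ embeds $F'$ in $L$, inducing $v'$. As $A$ is finitely generated, there is an $\epsilon$ with $0<|\epsilon|<1$ such that $g(b+\tau c/\epsilon)\in O_L[\tau]$ for all $g\in A$. Evaluation at $(x,a)=(b,c/\epsilon)$ therefore maps $O'$ and $B$, and hence $N$, into $O_L$. So for $h\in O'$, the series
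$$h(b+\tau c)=\sum_j\epsilon^j\,(D^jh)(b,c/\epsilon)\,\tau^j/j!$$
has constant reduction.
\end{proof}

For each minimal prime $\p$ over $tN$, the ring $N[w]_{\p[w]}$ is a discrete valuation ring containing $O'$. Let $\kappa_\p\supset E$ be its residue field. For $h\in O'$, the rational function $h(x+\tau a)$ has all its Taylor coefficients in this ring. It therefore has no poles with $|\tau|<1$, and is a quotient of integral polynomials with denominator of constant term 1. Reducing gives an embedding of fields over $k$,
$$\gamma_\p\colon E\to\kappa_\p(\tau).$$
We call the $\gamma_\p$ the {\it limit lines}. On a projective $k$-model of any field between $k$ and $E$, each limit line defines a map from $\P^1_{\kappa_\p}$ sending 0 to the generic point. They have two properties.
\begin{enumerate}
\item[(L1)] An element of $E$ which is constant along all limit lines lies in $k$.
\item[(L2)] The compositum $E\cdot\gamma_\p(F_0)$ has transcendence degree at least 3 over $E$.
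\end{enumerate}
The first follows from Lemma \ref{zoom}(4), since $N/tN$ is reduced. For the second, $\Spec(N/\p)$ is finite and surjective over a component of $\Spec(B/tB)$. So Lemma \ref{sweep} gives the statement with $F_0$ in place of $E$, and adjoining the independent variables $w_i$ changes nothing.

\section{Dimension 5}

The vector group $G=k^m$ acts on $E=F_0(w)$ by translating the $w_i$, and $E^G=F_0$. Since $k$ is rational over $\C$, it suffices to show that $E^G$ is rational over $k$.

A subfield of $E$ containing $k$, or a finite-dimensional $k$-subspace of $E$, is $G$-stable exactly when it is stable under the $\partial/\partial w_i$. Such a subspace consists of polynomials in $w$, because differentiation raises the order of poles. So $G$ acts on it unipotently.

\begin{lemma}
\label{descent}
Let $k\subset E_1\subset E_2=E_1(s)$ be $G$-stable subfields of $E$, with $s$ transcendental. Then $E_2^G$ is rational over $E_1^G$.
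\end{lemma}

\begin{proof}
A nontrivial birational action of the additive group is birationally a translation \cite{Rosenlicht}. Hence $E_1$ is rational over $E_1^G$, and so is $E_2$. The fields $E_2^G$ and $E_1$ are linearly disjoint over $E_1^G$. Thus $E_2^G$ has transcendence degree at most 1 over $E_1^G$, and L\"uroth's theorem, in its form for several variables \cite{Igusa}, applies.
\end{proof}

A $k$-subspace $V\subset E$ of dimension $r+1$ defines a geometrically integral variety $W_V$ spanning $\P^r_k$, whose generic point has a basis of $V$ as homogeneous coordinates. Call $V$ and $W_V$ {\it admissible} if $V$ is $G$-stable and every limit line has degree at most 1 on $W_V$. Projection from a $G$-stable linear subspace preserves admissibility.

All these varieties are geometrically rationally connected, as is any model of a field between $k$ and $E$. Indeed, the maximal rationally connected fibration is defined over $k$ and contracts the limit lines, and so its base is a point by (L1).

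\begin{lemma}
\label{admissible}
Let $W\subset\P^r_k$ be admissible.
\begin{enumerate}
\item[(1)] If $\dim W\leq 2$, then $W$ is a linear space or a quadric surface. In particular, $r\leq 3$.
\item[(2)] $W$ has a $G$-fixed $k$-point.
\item[(3)] If $W$ has minimal degree, meaning $\deg W=\operatorname{codim}W+1$, then $k(W)^G$ is rational over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\dim W>0$, then $W$ is covered by lines, by (L1). So a curve $W$ is a line. If a surface $W$ had only one line through a general point, the resulting map to the Grassmannian would contradict (L1). Classically, a surface with two lines through a general point is a plane or a quadric.

(2) Let $\theta\in\operatorname{Lie}G$ act on $k^{r+1}$, and let $\theta^j$ be its last nonzero power, with $j\geq 0$. For general $x\in W$, the limit of $\exp(s\theta)x$ as $s\to\infty$ is $\theta^jx$. So the linear projection $\theta^j$ maps $W$ onto a $G$-stable subvariety of $W$ fixed pointwise by $\theta$. Doing this successively for a basis of $\operatorname{Lie}G$, we get a subvariety $W_0\subset W$, fixed pointwise by $G$, which is the image of $W$ under a $G$-invariant linear projection. Thus $W_0$ is admissible and $k(W_0)\subset F_0$.

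If $m\leq 1$, then the rationally connected variety $W_0$ has a $k$-point, by Graber, Harris and Starr \cite{GHS}. If $m=2$, then $F_0$ has transcendence degree 3 over $k$. In that case (L2) says that $\gamma_\p(F_0)$ and $E$ are algebraically independent over $k$. So two general points of $W_0$ lie on a line in $W_0$. Then $W_0$ is a linear space, and it has a $k$-point.

(3) Use induction on $r$. Project from a fixed $k$-point $p\in W$, with image $W'$. If $W$ is a cone with vertex $p$, then $W'$ has minimal degree and $k(W)=k(W')(s)$, so Lemma \ref{descent} applies. Otherwise the projection has finite degree $e$, and
\begin{equation}
\label{degree}
e\deg W'=\deg W-\operatorname{mult}_pW.
\end{equation}
Since $\deg W'\geq\operatorname{codim}W'+1=\deg W-1$, the projection is birational and $W'$ has minimal degree.
\end{proof}

The next proof begins with the classical adjunction argument for varieties of small sectional genus.

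\begin{lemma}
\label{threefold}
Let $E_3\subset E$ be a $G$-stable field of transcendence degree $3$ over $k$. Suppose that $E_3$ contains an admissible space $V$ with $\dim V\geq 6$ and $\dim W_V=3$. Then $E_3^G$ is rational over $k$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth projective model of $E_3$ with a morphism to $W_V$, and let $M$ be the pullback of $O(1)$. It is big and basepoint-free. Choose $V$ so that $M^3$ is as small as possible. The space $H^0(Z,M)$ consists of the $h\in E_3$ with $\nu(h)\geq\min\nu(V)$ for all divisorial valuations $\nu$ of $E_3/k$. It is therefore $G$-stable and admissible, and we may assume that $V=H^0(Z,M)$. Write $W=W_V\subset\P^r_k$.

A nonconstant limit line on $Z$ is free and has $M$-degree 1. So $K_Z+2M$ has degree at most 0 on it. By (L1), it follows that $h^0(K_Z+2M)\leq 1$ and $h^0(K_Z+M)=0$. Let $S\in|M|$ and $\Gamma\in|M|_S|$ be general, and let $g$ be the genus of $\Gamma$. Rational connectedness and Kawamata--Viehweg vanishing give $H^1(O_Z)=H^1(O_S)=H^1(K_Z+M)=0$. By adjunction,
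$$g\leq h^0(K_S+M|_S)=h^0(K_Z+2M)\leq 1.$$
The same vanishing shows that $|M|$ cuts out a complete linear system on $\Gamma$, of dimension $r-2\geq 3$. That system is very ample. Hence $Z\to W$ is birational, and $\deg W=\operatorname{codim}W+1+g$. If $g=0$, we are done by Lemma \ref{admissible}(3).

Suppose that $g=1$. By Lemma \ref{admissible}(1), projection from a fixed $k$-point of $W$ has 3-dimensional image. By \eqref{degree}, it lowers $M^3$. So minimality forces $r=5$ and $\deg W=4$. Restricting to $S$ and $\Gamma$ gives $h^0(2M)\leq 6+5+8=19$. Hence $W$ lies on two independent quadrics $q_1,q_2$, and it is their complete intersection.

Since $K_Z+2M$ is effective, every line through a general point of $W$ has anticanonical degree 2 on $Z$. So there are only finitely many such lines, and $E\cdot\gamma_\p(E_3)$ has transcendence degree at most 1 over $E$. Let $c$ be the transcendence degree of $E_3^G$ over $k$. Then $F_0$ has transcendence degree $5-m-c$ over $E_3^G$, and (L2) gives $3\leq 1+(5-m-c)$. Thus $c\leq 3-m$. In particular, no nonzero element of $\operatorname{Lie}G$ acts trivially on $W$.

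There are two situations in which we can conclude at once.
\begin{enumerate}
\item[(a)] $W$ has a singular $G$-fixed $k$-point. By \eqref{degree}, projection from it is birational onto a quadric, and Lemma \ref{admissible}(3) applies.
\item[(b)] $W$ contains a $G$-stable line defined over $k$. The fibers of projection from the line are cut out by linear equations. The image $W'$ is $\P^3$ or a quadric surface, by Lemma \ref{admissible}(1). So $k(W)$ is $k(W')$ or $k(W')(s)$, and Lemmas \ref{descent} and \ref{admissible}(3) apply.
\end{enumerate}
If $m=0$, then $k=\C$ and (b) holds.

Next, suppose that some nonzero $\theta\in\operatorname{Lie}G$ kills $q_1$ and $q_2$. Then $\theta$ acts on $k^6$ by a nonzero nilpotent operator which is skew for both bilinear forms. Let $\eta$ be its last nonzero power. Then $\eta^2=0$ and
$$q_i(\eta x,x')=\pm q_i(x,\eta x').$$
So the image of $\eta$ gives a $G$-stable linear subspace of $W$. If $\eta$ has rank at least 2, then (b) holds. If $\eta$ has rank 1, its image is a fixed point $p$. Both linear forms $q_i(p,\cdot)$ then vanish on the hyperplane $\ker\eta$, so $p$ is singular and (a) holds.

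The group $G$ acts unipotently on $\langle q_1,q_2\rangle$, hence through a quotient of dimension at most 1. So in the remaining case $m=1$, and we can assume that $\theta q_2=q_1$ and $\theta q_1=0$. Let $p$ be a fixed $k$-point of $W$. By (a), we may suppose that it is smooth. The linear forms $h_i=q_i(p,\cdot)$ are then independent, with $\theta h_2=h_1$ and $\theta h_1=0$. Hence the open set $h_1\neq 0$ of $W$ is the product of $G$ with the slice $h_2=0$.

In coordinates with $p=[1,0,\ldots,0]$, write $q_i=2u_0h_i+r_i(u_1,\ldots,u_5)$. On the slice, $q_1=0$ determines $u_0$. So the slice is the surface $\{h_1=1,\ h_2=r_2=0\}$ in affine 3-space. It is geometrically integral of degree at most 2. Since $m=1$, it is rational over $k$ by Tsen's theorem. Its function field is $E_3^G$.
\end{proof}

\begin{proof} (Theorem \ref{main}, terminal 5-folds)
Let $\Lambda\subset O'$ be the $R'$-module of those polynomials in $K'[x]$ of degree at most 1 which lie in $O'$. As $O'$ is a localization of $A[w]$, the derivations $t^l\partial/\partial x_i$ preserve it for some $l$. So the coefficients of elements of $\Lambda$ have bounded denominators, and $\Lambda$ is free of rank 6.

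Its reduction is a 6-dimensional $k$-subspace $V\subset E$ containing 1. The base derivations $\theta_i$ preserve $\Lambda$, and $D^2$ kills it. Therefore $V$ is admissible. By Lemma \ref{admissible}(1), $W=W_V\subset\P^5_k$ has dimension at least 3.

If $\dim W=5$, then $v'$ is the Gauss valuation in linear coordinates taken from $\Lambda$. So $E=k(W)$, and Lemma \ref{admissible}(3) applies.

If $\dim W=4$, use a basis of $\Lambda$ to lift a $k$-point outside $W$ to a point $p\in\P^5(K')$. Projection from $p$ reduces to a finite map $W\to\P^4_k$ of degree $\deg W\geq 2$, and $E_p=k(\P^4)$. By Lemmas \ref{project} and \ref{good}, $W$ is a quadric and $E=k(W)(s)$. Lemmas \ref{descent} and \ref{admissible}(3) apply.

Finally, let $\dim W=3$. By Lemma \ref{project}, $E=E_y(s)$. Since $y$ is defined over $K$, the $\theta_i$ preserve $F_y$, and so $E_y$ is $G$-stable. The elements of $\Lambda$ vanishing at $y$ reduce to a 5-dimensional admissible subspace of $V$. Its variety $W'$ has dimension 3, by Lemma \ref{admissible}(1). So we can choose four of these elements whose three ratios have algebraically independent residues. The field $F_y$ is a simple transcendental extension of the field generated by these ratios over $K'$. By the ruled residue theorem, $E_y=E_3(s')$, where $E_3$ is the algebraic closure of $k(W')$ in $E$. This field is $G$-stable and contains $V$. By Lemma \ref{threefold}, $E_3^G$ is rational over $k$. Two applications of Lemma \ref{descent} show that $E^G$ is rational over $k$.

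In every case, $\C(X_0)=E^G$ is rational over $k$, and hence over $\C$.
\end{proof}

\end{document}
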